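# Linear inequalities for the number of hypersurfaces containing a projective variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all linear inequalities satisfied by the Hilbert functions of irreducible projective varieties of given dimension. They say that a normalized Hilbert function is non-decreasing. In characteristic zero we solve the same problem for smooth linearly normal varieties, and for the Hilbert function of a smooth variety taken together with all the numbers $h^i(\mathcal O_X(m))$.

## 1. Introduction

Let $X\subset\mathbb P^n$ be a non-degenerate irreducible variety of dimension $k\ge1$, codimension $c$ and degree $d$. It lies on $\binom{n+m}n-h_X(m)$ linearly independent hypersurfaces of degree $m$, where $h_X$ is its Hilbert function. Put $A(m)=\binom{m+k}k$. A classical estimate, due to Castelnuovo for $m=2$, reads
$$h_X(m)\ge A(m)+c\,A(m-1).\tag{1.1}$$
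For $m\ge 2$, equality characterizes the varieties of minimal degree. L'vovsky [Lv] used inflection points to treat the extremal and the next to extremal case for curves in any characteristic; for higher dimensions see [H] and [P].

Estimate (1.1) is a linear inequality between $h_X(1)=c+k+1$ and $h_X(m)$. In this paper we determine all such inequalities. For $m\ge1$ put
$$e_m=\frac{h_X(m)-A(m)}{A(m-1)},$$
so that (1.1) says $e_m\ge e_1$.

**Theorem 1.1.** *For every $X$ as above,*
$$c=e_1\le e_2\le e_3\le\dots\le d-1.$$
*For a given $m\ge1$ the following are equivalent:*

(i) $e_m=e_{m+1}$;

(ii) $e_m=d-1$;

(iii) *$X$ is $m$-normal and its $\Delta$-genus is $0$.*

Thus the number of hypersurfaces of degree $m$ containing $X$ gives a sharp upper bound for the number of those of degree $m+1$.

**Theorem 1.2.** *Every linear inequality satisfied by the Hilbert functions of all smooth $k$-dimensional varieties follows from $0\le e_1\le e_2\le\cdots$.*

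To describe the whole cohomology of the ideal sheaf of $X$, one needs the numbers $h^i(\mathcal O_X(m))$ as well. A *table* is a collection of functions $(r;\gamma_0,\dots,\gamma_k)$ from $\mathbb Z$ to $\mathbb R$. The table $T(X)$ of $X$ is given by $r=h_X$ and $\gamma_i(m)=h^i(\mathcal O_X(m))$.

A *root sequence* is a sequence of integers $z=(z_1>\dots>z_k)$. Put $P_z(m)=\prod_l(m-z_l)$ and
$$\gamma^z_i(m)=\begin{cases}|P_z(m)|&\text{if exactly $i$ of the $z_l$ exceed $m$,}\\0&\text{otherwise.}\end{cases}$$
For an integer $t>z_1$, let $T^{z,t}$ be the table with $\gamma_i=\gamma^z_i$ and
$$r(m)=\begin{cases}P_z(m)&\text{if }m\ge t,\\0&\text{if }m<t.\end{cases}$$
Call $z$ *admissible* if $z_1\ge0$ and the negative terms of $z$, if there are any, are $-1,-2,\dots,-j$ for some $j$. Call $(z,t)$ admissible if $z$ is admissible and $t>z_1$. Our main result is the following.

**Theorem 1.3.** *Suppose that the characteristic is zero.*

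(i) *If $X$ is smooth of dimension $k$, then $T(X)-T(\mathbb P^k)$ is a finite linear combination, with positive rational coefficients, of tables $T^{z,t}$ with $(z,t)$ admissible.*

(ii) *For every admissible $(z,t)$ there are smooth $k$-dimensional varieties $X_\nu$ and numbers $D_\nu\to\infty$ such that $T(X_\nu)/D_\nu\to T^{z,t}$.*

(iii) *A linear inequality $\lambda(T(X))\ge b$ holds for all smooth $k$-dimensional varieties if and only if it holds for $\mathbb P^k$ and $\lambda(T^{z,t})\ge0$ for all admissible $(z,t)$.*

Admissibility is the numerical form of connectedness and Kodaira vanishing. So these two facts are the only geometric input needed, beyond what holds for all graded modules.

Theorem 1.3 also shows how much faster the Hilbert function grows when the embedding is complete. For $m\ge2$ put
$$Q(m)=(m-1)\binom{m+k-1}{k-1},\qquad g_m=\frac{h_X(m)-A(m)-c\,A(m-1)}{Q(m)}.$$

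**Theorem 1.4.** *Suppose that the characteristic is zero. If $X$ is smooth and linearly normal, then $0\le g_2\le g_3\le\cdots$. Every linear inequality satisfied by the Hilbert functions of all smooth linearly normal $k$-dimensional varieties follows from these and from $c\ge0$.*

For example, a smooth linearly normal curve other than a rational normal curve has $g_2\ge1$. Hence $h_X(m)\ge m(n+1)$ for all $m\ge2$, which is the second bound of [Lv].

These theorems describe convex hulls. They do not say which individual Hilbert functions occur, and they do not touch the non-linear restrictions of higher Castelnuovo theory [EGH]; see Remark 6.2.

The proofs rest on three ideas. First, we replace the vanishing sequence at one point, used in [Lv], by initial terms along a whole fibre of a projection $X\to\mathbb P^k$. Connectedness of linear sections bounds the orders of vanishing, and this yields Theorem 1.1. Second, the Eisenbud–Schreyer decomposition [ES] of the cohomology of a vector bundle can be refined so that it also accounts for the Hilbert function of a submodule of sections (Proposition 4.2). Third, every admissible table is approached by products of fibre products of rational curves, one of which is a very sparse monomial curve (Proposition 5.3).

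For monomial curves, the monotonicity in Theorem 1.1 is Lev's theorem on iterated sumsets [Le]; see also [GMR]. Upper bounds of the type $e_m\le d-1$ are classical (cf. [Ch]). Counting sections by their initial terms is Okounkov's method [O], and Lemma 3.2 is the usual normalized matching argument.

Cones of Hilbert functions of modules were studied in [BS], and decompositions of local cohomology tables of modules in [DS] and [CD]. Section 4 is in the spirit of these papers and uses the truncated Euler characteristics of [ES]. The products in Section 5 imitate the construction of supernatural bundles in [ES]. The finer question of which bundles arise from finite covers is studied in [DP] and [VV].

### 1.1. Notation and conventions

The ground field $K$ is algebraically closed, of any characteristic unless stated otherwise. Varieties are reduced, irreducible and non-degenerate in their ambient projective spaces. We put $h_X(m)=0$ for $m<0$.

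The $\Delta$-genus of $X$ is $d+k-h^0(\mathcal O_X(1))$. We call $X$ *$m$-normal* if $h_X(m)=h^0(\mathcal O_X(m))$, and *linearly normal* if it is $1$-normal.

A *linear inequality* has the form $\lambda(T)\ge b$, where $b\in\mathbb R$ and $\lambda$ is a real linear combination of finitely many entries of $T$. It *follows* from a list of inequalities if it is a non-negative combination of them and of $1\ge0$. Limits of tables are taken entry by entry.

## 2. Preliminaries on supernatural tables

We recall two theorems of Eisenbud and Schreyer. Root sequences are ordered termwise. For a sheaf $F$ on $\mathbb P^k$, let $\gamma(F)$ be the collection of numbers $\gamma_i(m)=h^i(F(m))$.

**Theorem 2.1** ([ES, Theorem 0.5]). *For every vector bundle $F$ on $\mathbb P^k$ there are root sequences $z^1<\dots<z^q$ and positive rational numbers $c_1,\dots,c_q$ such that $\gamma(F)=\sum_\nu c_\nu\gamma^{z^\nu}$.*

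Sheafifying the pure resolutions of modules of finite length given by [ES, Theorem 0.1], one obtains the following.

**Theorem 2.2.** *For any integers $l_0>\dots>l_{k+1}$ there are positive integers $\beta_i$ and an exact sequence on $\mathbb P^k$*
$$0\to\mathcal O(l_{k+1})^{\beta_{k+1}}\to\dots\to\mathcal O(l_1)^{\beta_1}\to\mathcal O(l_0)^{\beta_0}\to0.$$

The translates of the polynomial $\binom{x+k}k$ span all polynomials of degree at most $k$. Taking Euler characteristics of twists of this sequence therefore gives
$$\sum_i(-1)^i\beta_iP(l_i)=0\qquad\text{whenever }\deg P\le k.\tag{2.1}$$

## 3. Orders of vanishing along a fibre

Choose a linear space of codimension $k$ that meets $X$ transversally in $d$ smooth points $p_1,\dots,p_d$. Project from a hyperplane of this space that misses these points. We obtain a finite morphism $X\to\mathbb P^k$ which is étale along the fibre $\Gamma=\{p_1,\dots,p_d\}$ over a point $p$.

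Let $Y$ be the normalization of $X$, let $\pi\colon Y\to\mathbb P^k$ be the induced morphism, and put $L=\pi^*\mathcal O(1)$. If $R$ is the homogeneous coordinate ring of $X$, then
$$S=K[x_0,\dots,x_k]\ \subset\ R\ \subset\ \widetilde R=\bigoplus_mH^0(Y,L^m).$$

Assume that $p=(1:0:\dots:0)$. Put $t_j=x_j/x_0$, and let $\mathfrak m$ be the maximal ideal of $K[[t_1,\dots,t_k]]$. For $f\in\widetilde R_m$, let $f_i$ be the expansion of $f/x_0^m$ at $p_i$ as a power series in $t_1,\dots,t_k$. Put
$$\delta f=(f_2-f_1,\dots,f_d-f_1).$$
The map $\delta$ vanishes on $S$. Moreover, $\delta(x_0f)=\delta f$, and $\delta(x_jf)=t_j\,\delta f$ for $j\ge1$.

**Lemma 3.1.** *Let $\Lambda\subset\mathbb P^k$ be a linear subspace through $p$, and let $f\in\widetilde R_m$, $m\ge1$. Suppose that the restriction of $\delta f$ to $\Lambda$ vanishes at $p$ to order at least $m$. Then there is $s\in S_m$ such that $f-s$ vanishes on the set $\pi^{-1}(\Lambda)$.*

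*Proof.* Let $s$ be the homogenized Taylor polynomial of degree $m$ of $f_1$, and replace $f$ by $f-s$. Now $f_1|_\Lambda$ has order greater than $m$, and every $f_i|_\Lambda$ has order at least $m$. If $\Lambda=\{p\}$, we are done.

Otherwise let $\ell\subset\Lambda$ be a line through $p$. The reduced curve $C=\pi^{-1}(\ell)_{\rm red}$ is connected, since $Y$ is irreducible and $\pi$ is finite and surjective [FL, Theorem 2.1]. Let $y$ be a linear form whose only zero on $\ell$ is $p$. Then $y/x_0$ is a local parameter on $C$ at each $p_i$, and $y$ has no other zeros on $C$. Hence $f/y^m$ is a regular function on $C$, so it is constant. It vanishes at $p_1$, so $f$ vanishes on $C$. The lines $\ell$ cover $\Lambda$. ∎

Taking $\Lambda=\mathbb P^k$, we see that $\delta$ induces an injection
$$\widetilde R_m/S_m\hookrightarrow\bigl(K[[t_1,\dots,t_k]]/\mathfrak m^m\bigr)^{d-1}.\tag{3.1}$$
The right-hand side has dimension $(d-1)A(m-1)$.

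Let $\epsilon_2,\dots,\epsilon_d$ be the standard basis of $K^{d-1}$. Order the terms $t^a\epsilon_i$ first by degree, then lexicographically in $a$, then by $i$. The *initial term* of a non-zero vector of power series is its least term.

By (3.1), the initial term of $\delta f$ has degree less than $m$ for every $f\in R_m\setminus S_m$. Let $B_{m,i}$ be the set of monomials $x_0^{m-1}t^a\in S_{m-1}$ such that $t^a\epsilon_i$ is one of these initial terms. A finite-dimensional space has as many initial terms as its dimension, so
$$h_X(m)-A(m)=\sum_{i=2}^d|B_{m,i}|.\tag{3.2}$$
For a set $B$ of monomials, put $\partial B=\{x_ju\mid u\in B,\ 0\le j\le k\}$. Our order is compatible with multiplication by the $t_j$, whence
$$\partial B_{m,i}\subset B_{m+1,i}.\tag{3.3}$$

**Lemma 3.2.** *If $B$ is a set of monomials of degree $m-1$ in $x_0,\dots,x_k$, then*
$$\frac{|\partial B|}{A(m)}\ge\frac{|B|}{A(m-1)}.$$
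*If equality holds, then $B$ is empty or contains all monomials of degree $m-1$.*

*Proof.* Join each monomial $u$ of degree $m-1$ to $x_ju$ by an edge whose weight is the exponent of $x_j$ in $x_ju$. The weights at a monomial of degree $m-1$ add up to $m+k$. The weights at a monomial of degree $m$ add up to $m$. Hence $(m+k)|B|\le m|\partial B|$, and this is the required inequality because $A(m)/A(m-1)=(m+k)/m$.

In case of equality no edge leaves $B\cup\partial B$. The graph is connected, and the second assertion follows. ∎

## 4. Submodules of modules of sections

In this section $F$ is a vector bundle on $\mathbb P^k$, and $M\subset\bigoplus_mH^0(F(m))$ is a graded $S$-submodule with $M_m=H^0(F(m))$ for $m\gg0$. Write $\gamma(F)=\sum c_\nu\gamma^{z^\nu}$ as in Theorem 2.1, and put $\sigma_\nu(m)=\gamma_0^{z^\nu}(m)$. Thus $\sigma_\nu(m)>0$ if and only if $m>z^\nu_1$.

**Lemma 4.1.** *If $\sigma_\nu(m)>0$, then*
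$$\sigma_\nu(m+1)\dim M_m-\sigma_\nu(m)\dim M_{m+1}\le\sum_{\mu<\nu}c_\mu\bigl(\sigma_\nu(m+1)\sigma_\mu(m)-\sigma_\nu(m)\sigma_\mu(m+1)\bigr).$$

*Proof.* Put $z=z^\nu$. Apply Theorem 2.2 to the integers $m+1>m>z_1>\dots>z_k$ and tensor with $F$. This gives an exact sequence
$$0\to G_k\to\dots\to G_1\to F(m)^a\to F(m+1)^b\to0,\qquad G_j=F(z_j)^{\alpha_j}.$$
By (2.1), every polynomial $P$ of degree at most $k$ satisfies
$$aP(m)-bP(m+1)=\sum_{j=1}^k(-1)^{j-1}\alpha_jP(z_j).\tag{4.1}$$
Taking $P=P_z$, we get $a:b=\sigma_\nu(m+1):\sigma_\nu(m)$.

Let $E_j$ be the image of $G_j$ in the next term of the sequence, and put $E_{k+1}=0$. The map $F(m)^a\to F(m+1)^b$ is given by a matrix of linear forms, so it sends $M_m^a$ to $M_{m+1}^b$. Its kernel is $E_1$. Therefore
$$a\dim M_m-b\dim M_{m+1}\le h^0(E_1).\tag{4.2}$$

Put $\chi_j=h^j-h^{j-1}+\dots\pm h^0$. Cut the cohomology sequence of $0\to E_{j+1}\to G_j\to E_j\to0$ at $H^j(E_{j+1})$. This gives
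$$\chi_{j-1}(E_j)\le\chi_{j-1}(G_j)+\chi_j(E_{j+1}).$$
Adding these inequalities for $j=1,\dots,k$, we find that $h^0(E_1)\le\varphi(\gamma(F))$, where
$$\varphi(\gamma)=\sum_{j=1}^k\alpha_j\sum_{i=0}^{j-1}(-1)^{j-1-i}\gamma_i(z_j).$$

It remains to evaluate $\varphi(\gamma^w)$ for $w=z^\mu$.

If $\mu\ge\nu$, then $w_j\ge z_j$ for all $j$. So either $z_j$ is a root of $P_w$, or at least $j$ terms of $w$ exceed $z_j$. In both cases $\gamma^w_i(z_j)=0$ for $i<j$. Hence $\varphi(\gamma^w)=0$.

If $\mu<\nu$, then at most $j-1$ terms of $w$ exceed $z_j$, so the $j$-th inner sum equals $(-1)^{j-1}P_w(z_j)$. Since $m>w_1$, formula (4.1) gives $\varphi(\gamma^w)=a\sigma_\mu(m)-b\sigma_\mu(m+1)$.

Together with (4.2), this proves the lemma. ∎

**Proposition 4.2.** *The table with $r(m)=\dim M_m$ and $\gamma=\gamma(F)$ is a finite non-negative rational combination of the tables $T^{z^\nu,t}$, $t>z^\nu_1$.*

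*Proof.* For each $m$ we have $0\le\dim M_m\le\sum c_\nu\sigma_\nu(m)$, and the indices $\nu$ with $\sigma_\nu(m)>0$ form an initial segment. Hence there are unique rational numbers $\theta_\nu(m)\in[0,1]$ such that
$$\dim M_m=\sum_\nu\theta_\nu(m)\,c_\nu\,\sigma_\nu(m)\tag{4.3}$$
and the following two conditions hold:

- $\theta_\nu(m)=0$ whenever $\sigma_\nu(m)=0$;
- if $\theta_\nu(m)>0$, then $\theta_\mu(m)=1$ for all $\mu<\nu$.

In other words, the summands are filled in the order of increasing $\nu$.

We claim that $\theta_\mu(m+1)\ge\theta_\mu(m)$ for all $\mu$ and $m$. This is clear if $M_m=0$. Otherwise let $\nu$ be the last index with $\theta_\nu(m)>0$. Substituting (4.3) into Lemma 4.1 and dividing by $\sigma_\nu(m)$, we get
$$\dim M_{m+1}\ge\sum_{\mu<\nu}c_\mu\sigma_\mu(m+1)+\theta_\nu(m)\,c_\nu\,\sigma_\nu(m+1).$$
This proves the claim.

We have $\theta_\nu(m)=0$ for $m\le z_1^\nu$ and $\theta_\nu(m)=1$ for $m\gg0$. So our table equals
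$$\sum_\nu\ \sum_{t>z_1^\nu}c_\nu\bigl(\theta_\nu(t)-\theta_\nu(t-1)\bigr)T^{z^\nu,t},$$
and this sum is finite. ∎

## 5. Sparse monomial curves and their fibre products

We start with the familiar digit construction of a thin additive basis. For a set $\mathcal A$ of integers, $m\mathcal A$ denotes the set of sums of $m$ of its elements. Intervals are intervals of integers.

**Lemma 5.1.** *Let $s\ge1$, $b\ge2$ and $N=2b^s$. There is a set $\mathcal A\subset[0,N]$ containing $0$ and $N$ such that $|\mathcal A|\le4sb$ and $m\mathcal A=[0,mN]$ for all $m\ge s$.*

*Proof.* Put
$$\mathcal A_0=\{jb^s+ab^i\mid j\in\{0,1\},\ 0\le a<b,\ 0\le i<s\},\qquad\mathcal A=\mathcal A_0\cup(N-\mathcal A_0).$$
Expansion in base $b$ shows that $s\mathcal A_0$ contains $[0,(s+1)b^s-1]$, and hence $[0,sN/2]$. By symmetry $s\mathcal A=[0,sN]$. Adding copies of $0$ and $N$ gives the assertion for $m>s$. ∎

The next statement concerns curves, so a root sequence is a single integer.

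**Proposition 5.2.** *Let $t>z\ge0$, and assume that the characteristic is zero if $z>0$. There are smooth curves $C_b$, $b\ge2$, and numbers $D_b\to\infty$ such that $T(C_b)/D_b\to T^{z,t}$.*

*Proof.* Put $s=t-z$, and take $N$ and $\mathcal A$ from Lemma 5.1. Consider the graded rings
$$S=K[u^N,v^N]\ \subset\ B=K[u^av^{N-a}\mid a\in\mathcal A]\ \subset\ R^{(0)}=\bigoplus_mK[u,v]_{mN}.$$
We have $B_m=R^{(0)}_m$ for $m\ge s$. For $0\le m<s$ we have $\dim B_m\le(4sb)^m=o(N)$ as $b\to\infty$.

The inclusion $S\subset R^{(0)}$ defines the $N$-th power map $f_0\colon\mathbb P^1\to\mathbb P^1$. Let $f_1,\dots,f_z$ be compositions of $f_0$ with automorphisms of the target, chosen so that the branch loci of $f_0,\dots,f_z$ are pairwise disjoint. Let $R^{(i)}$ be the ring $R^{(0)}$ with the $S$-algebra structure defined by $f_i$. As an $S$-module, each $R^{(i)}$ is isomorphic to $S\oplus S(-1)^{N-1}$.

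Let $f\colon C\to\mathbb P^1$ be the fibre product of $f_0,\dots,f_z$, and put $L=f^*\mathcal O(1)$. Over each point at most one factor is ramified, so $C$ is smooth. Further,
$$f_*\mathcal O_C\cong\bigl(\mathcal O\oplus\mathcal O(-1)^{N-1}\bigr)^{\otimes(z+1)}.\tag{5.1}$$
In particular $h^0(\mathcal O_C)=1$, so $C$ is irreducible.

Put $D_b=N^{z+1}$. The summands of (5.1) have degrees between $-z-1$ and $0$, and all but $O(N^z)$ of them equal $\mathcal O(-z-1)$. Hence
$$h^i(C,L^m)/D_b\to h^i(\mathbb P^1,\mathcal O(m-z-1))=\gamma_i^z(m).$$

The section ring of $L$ is $R^{(0)}\otimes_S\dots\otimes_SR^{(z)}$. Since the $R^{(i)}$ are free over $S$, it contains
$$R=B\otimes_SR^{(1)}\otimes_S\dots\otimes_SR^{(z)}$$
as a subring of finite codimension. This subring is generated in degree $1$. It is therefore the homogeneous coordinate ring of an embedded copy $C_b$ of $C$, with $\mathcal O_{C_b}(1)=L$. Its Hilbert function is
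$$h_{C_b}(m)=\sum_{j=0}^z\binom zj(N-1)^j\dim B_{m-j}.$$
The terms with $j<z$ are $O(N^z)$. Hence $h_{C_b}(m)/D_b$ tends to $m-z$ if $m-z\ge s$, and to $0$ otherwise. ∎

**Proposition 5.3.** *Let $(z,t)$ be admissible, and assume that the characteristic is zero if $z_1>0$. There are smooth $k$-dimensional varieties $X_b$ and numbers $D_b\to\infty$ such that $T(X_b)/D_b\to T^{z,t}$.*

*Proof.* Write $z=(z_1,\dots,z_{k-j},-1,\dots,-j)$, where $0\le j<k$ and $z_{k-j}\ge0$. Put $t_1=t$, and $t_l=z_l+1$ for $2\le l\le k-j$. Let $C_{l,b}$ and $D_{l,b}$ be given by Proposition 5.2 for the pair $(z_l,t_l)$. Consider the Segre product
$$X_b=C_{1,b}\times\dots\times C_{k-j,b}\times\mathbb P^j,\qquad D_b=\frac1{j!}\prod_lD_{l,b}.$$

The cohomology of $\mathcal O_{\mathbb P^j}(m)$ has dimension $|(m+1)\cdots(m+j)|/j!$. It lies in degree $0$ if $m\ge0$ and in degree $j$ if $m<-j$. By the Künneth formula,
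$$h^i(\mathcal O_{X_b}(m))/D_b\to\gamma^z_i(m).$$

The Hilbert function of a Segre product is the product of the Hilbert functions of the factors. Since $t_l\le t_1=t$ for all $l$, the ratio $h_{X_b}(m)/D_b$ tends to $P_z(m)$ for $m\ge t$ and to $0$ for $m<t$. ∎

## 6. Proofs of main results

*Proof of Theorem 1.1.* Clearly $e_1=c$. The injection (3.1) gives $e_m\le d-1$. Formulas (3.2) and (3.3) and Lemma 3.2 give $e_m\le e_{m+1}$. In particular, (ii) implies (i).

(i)⇒(ii). If $e_m=e_{m+1}$, then each $B_{m,i}$ is either empty or the set of all monomials of degree $m-1$, and $B_{m+1,i}=\partial B_{m,i}$.

The number of indices $i$ with $x_0^{m-1}\in B_{m,i}$ is the rank of the map $f\mapsto\delta f(0)$ on $R_m$, which equals $h_\Gamma(m)-1$. The same holds in degree $m+1$. It follows that $h_\Gamma(m)=h_\Gamma(m+1)$.

The Hilbert function of a finite set increases strictly until it reaches the number of points, so $h_\Gamma(m)=d$. Hence no $B_{m,i}$ is empty, and $e_m=d-1$.

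(ii)⇒(iii). For all $l\ge m$ we have $e_l=d-1$, so $R_l=\widetilde R_l$ by (3.1). Thus $X=Y$ and $X$ is $m$-normal. Moreover, (3.1) is bijective.

Fix $v\in K^{d-1}$. We show by descending induction on $l=m,\dots,1$ that some $f\in\widetilde R_l$ satisfies
$$\delta f\equiv t_1^{l-1}v\pmod{\mathfrak m^l}.$$
For $l=m$ this follows from the bijectivity of (3.1).

Suppose that $f$ has been found and $l\ge2$. By Lemma 3.1, applied to the hyperplane $\Lambda=\{x_1=0\}$, some $f-s$ with $s\in S_l$ vanishes on $\pi^{-1}(\Lambda)$. Each component of $\pi^{-1}(\Lambda)$ maps onto $\Lambda$, so it contains a point $p_i$, at which $\pi$ is étale. Hence the divisor of $x_1$ on $Y$ is reduced. Since $Y$ is normal, $f-s=x_1f'$ with $f'\in\widetilde R_{l-1}$. Then $\delta f'\equiv t_1^{l-2}v\pmod{\mathfrak m^{l-1}}$, as required.

The case $l=1$ shows that (3.1) is bijective in degree $1$. Thus $h^0(\mathcal O_X(1))=k+d$, and the $\Delta$-genus is $0$.

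(iii)⇒(ii). Let $X'$ be the image of $X$ under the complete linear system $|\mathcal O_X(1)|$. It has $e_1=d-1$, and hence $e_m=d-1$. So
$$h_X(m)=h^0(\mathcal O_X(m))\ge h_{X'}(m)=A(m)+(d-1)A(m-1),$$
which gives (ii) for $X$. ∎

*Proof of Theorem 1.3.* (i) Let $\pi\colon X\to\mathbb P^k$ be a finite linear projection, and let $S\subset R$ be as in Section 3. Since $X$ is smooth, $\pi$ is flat. The trace gives a splitting $\pi_*\mathcal O_X=\mathcal O\oplus F$, where $F$ is a vector bundle.

The module $M=R/S$ embeds in $\bigoplus H^0(F(m))$ and coincides with it in large degrees. The table of the pair $(M,F)$ is $T(X)-T(\mathbb P^k)$. By Proposition 4.2, it remains to check that every root sequence $z$ occurring in $\gamma(F)$ is admissible.

Since $X$ is connected, $h^0(F(m))=0$ for $m\le0$. As $\gamma_0^z(z_1+1)>0$, this gives $z_1\ge0$.

By Kodaira vanishing, $h^i(F(m))=0$ for $m<0$ and $i<k$. Hence no negative integer lies strictly between two consecutive terms of $z$. So $z$ is admissible.

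(ii) This is Proposition 5.3.

(iii) The conditions are sufficient by (i). Conversely, suppose that the inequality holds for all smooth varieties. Then it holds for $\mathbb P^k$. Dividing $\lambda(T(X_\nu))\ge b$ by $D_\nu$ and passing to the limit in (ii), we get $\lambda(T^{z,t})\ge0$. ∎

*Proof of Theorem 1.2.* Put $e_0=0$. For $m\ge1$ we have
$$h_X(m)=A(m)+A(m-1)\sum_{t=1}^m(e_t-e_{t-1}).$$
So any linear inequality for $h_X$ can be written as
$$\alpha_0+\sum_{t\ge1}\alpha_t(e_t-e_{t-1})\ge0$$
with finitely many non-zero coefficients. Suppose that it holds for all smooth varieties. Taking $X=\mathbb P^k$ gives $\alpha_0\ge0$.

Now apply Proposition 5.3 to $z=(0,-1,\dots,1-k)$ and any $t\ge1$. This is allowed in every characteristic. Here $P_z(m)=k!\,A(m-1)$. For the resulting varieties, $e_m/D_b$ therefore tends to $k!$ if $m\ge t$ and to $0$ if $m<t$. Hence $\alpha_t\ge0$. ∎

*Proof of Theorem 1.4.* Decompose $T(X)-T(\mathbb P^k)$ as in Theorem 1.3(i).

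The only admissible sequence with $z_1=0$ is $(0,-1,\dots,1-k)$. It can occur only with $t=1$, since otherwise $h_X(1)<h^0(\mathcal O_X(1))$. The tables with $z_1\ge1$ have $r(1)=0$. So the contribution of the sequence with $z_1=0$ to $h_X(m)-A(m)$ is exactly $c\,A(m-1)$.

Every other admissible $z$ satisfies $z\ge w$, where $w=(1,-1,-2,\dots,1-k)$. Note that $P_w(m)=(k-1)!\,Q(m)$. For $m\ge2$, the contribution of $T^{z,t}$ to $g_m$ is zero if $m<t$. If $m\ge t$, it is a fixed positive multiple of
$$\prod_{l=1}^k\frac{m-z_l}{m-w_l}.$$
Each factor is positive and non-decreasing for $m>z_1$. Hence $0\le g_2\le g_3\le\cdots$.

For the second assertion put $g_1=0$, and write a valid inequality in the form
$$\alpha_0+\alpha_1c+\sum_{t\ge2}\alpha_t(g_t-g_{t-1})\ge0.$$
The space $\mathbb P^k$ and the smooth rational normal scrolls have $g_m=0$ for all $m$. They give $\alpha_0\ge0$ and, as $c\to\infty$, $\alpha_1\ge0$.

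Fix $t\ge2$. By the maximal rank theorem of Ballico and Ellia [BE], for all large $n$ and all $g\ge0$ there is a smooth linearly normal curve $C\subset\mathbb P^n$ of genus $g$ and degree $g+n$ with
$$h_C(m)=\min\Bigl\{\tbinom{n+m}m,\ m(g+n)+1-g\Bigr\}\qquad(m\ge1).$$
Take $g=\lfloor n^{t-1/2}\rfloor$ and let $n\to\infty$. Then $h_C(m)/g$ tends to $0$ for $m<t$ and to $m-1$ for $m\ge t$.

The Segre product $C\times\mathbb P^{k-1}$ is smooth and linearly normal. For it, $c/g\to0$, while $g_m/g$ tends to $0$ for $m<t$ and to $1$ for $m\ge t$. Hence $\alpha_t\ge0$. ∎

**Remark 6.1.** The proof of Theorem 1.3(i) uses only that $X$ is Cohen–Macaulay and that $H^i(\mathcal O_X(m))=0$ for $m<0$ and $i<k$. So in characteristic zero, every linear inequality for tables that holds for smooth varieties also holds for all varieties with these two properties.

**Remark 6.2.** One cannot dispense with convex hulls. For a curve in characteristic zero, Castelnuovo's argument gives $h_X(2)\ge n+1+\min\{d,2n-1\}$. Hence $e_2<\frac32e_1$ implies $e_m\le d-1\le2e_2-e_1$ for all $m$. So the non-decreasing sequence $(1,1,2,2,\dots)$ is not a limit of multiples of sequences $(e_m)$ of individual curves.
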